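\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Mb}{\overline M}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fM}{\mathfrak M}
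\newcommand{\fO}{\mathfrak O}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fR}{\mathfrak R}

\title{Quasimap wall-crossing with singular base points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Zhou's wall-crossing formula describes how the virtual class changes when the rational tails of a stable map are traded for base points. We extend it to subcurves of any genus and degree, attached at any number of points. For every GIT target, orbifolds included, and every extremal assignment of unmarked components, we construct a proper Deligne--Mumford stack of quasimaps whose base points may be singular points of the curve. Its virtual class is a graph sum of Gromov--Witten classes and polynomial parts of new $I$-functions, which satisfy a mirror theorem in all genera. We compute the $I$-function of a node for complete intersections. Combined with the BCOV Feynman rule, this shows that the series counting quasimaps from Deligne--Mumford stable curves to the quintic is a rational function.
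\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
A stable map to a GIT quotient can be simplified by deleting a rational tail and recording its degree as a base point. Doing this for the tails of degree less than $1/\epsilon$ leads to the $\epsilon$-stable quasimaps of \cite{CKM,CCK}. Ciocan-Fontanine and Kim \cite{CK} conjectured that the virtual class then changes by insertions of the polynomial part of the $I$-function. Zhou proved this for all targets and genera \cite[Theorem 1.11.1]{Zh}.

We show that the restriction to rational tails is unnecessary. A subcurve of genus $h$ and degree $\ell$, attached at $m$ points, can be traded for a base point of length $\ell$ at a singularity of genus $h$ with $m$ branches. The correction is again the polynomial part of an $I$-function, now in $m$ variables. Zhou's theorem is the case $(h,m)=(0,1)$.

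\subsubsection{Relation to others' work}
Zhou's theorem has been extended to $K$-theory \cite{ZZ}, to GIT bundles \cite{ST}, and to twisted theories with light markings \cite{GZZ}. Stephens \cite{St} studies the semistable objects on a wall, and Nesterov \cite{Ne} applies Zhou's method to branched covers. The quasimaps in these works have nodal domains and smooth base points.

The combinatorial rules for contracting subcurves of stable curves are due to Smyth \cite{Sm}. Maps from singular curves of genus one, obtained by contracting subcurves of degree zero, appear in \cite{Vi,BCM}. Our concern is with subcurves of positive degree, whose contraction destroys both the map and the principal bundle. The degenerate bundles that we use are modeled on those of Schmitt \cite{Sc} and Jarvis \cite{Ja}. A comparison of virtual classes through a correspondence was made for stable quotients by Manolache \cite{Ma2}.

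\subsubsection{Summary of the results}
We construct the moduli spaces (Theorem~\ref{thm:moduli}), prove the wall-crossing formula in Chow groups (Theorem~\ref{thm:main}), and prove a mirror theorem in all genera (Theorem~\ref{thm:mirror}). We do not use Zhou's theorem, and we recover it in Section~\ref{sec:eps}. For complete intersections, the formula for contracting all rational tails and bridges is explicit (Proposition~\ref{prop:bridge}).

There are three limitations. We never contract a marked component. The moduli spaces depend on auxiliary choices (Section~\ref{sec:pres}), and we do not study this dependence. We have no closed expression for the $I$-functions of positive genus or with more than two branches.

\subsection{The target space}
Let $W$ be a complex affine variety with local complete intersection singularities, acted on by a reductive group $G$. Let $\theta$ be a character such that $W^{\rm ss}=W^{\rm s}$ is smooth and nonempty, and put $X=[W^{\rm s}/G]$. As in \cite{Zh}, we take the affine quotient to be a point. We replace $\theta$ by a multiple, so that $\theta$-semi-invariants $x_0,\dots,x_N$ cut out the unstable locus and embed the coarse space $\underline X$ in $\PP^N$. We assume $N\geq1$.

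Let $Y$ be the rigidified cyclotomic inertia stack of $X$, with its involution $\iota$ and its order function $\mathbf r$. Markings are gerbes without a chosen section, as in \cite{AGV,CCK}, so evaluation maps take values in $Y$. See \cite[\S1.6]{Zh} for the translation to the other convention. All $\psi$-classes are those of coarse curves.

A curve class is a homomorphism $\beta$ from the character group of $G$ to $\mathbb Q$, and its degree is $\beta(\theta)$. We index moduli spaces by degree. \emph{In every virtual class, the part of curve class $\beta$ is weighted by $q^\beta$.}

\subsection{The moduli of $\cZ$-stable quasimaps}
A \emph{graph} is connected, has $n$ labeled legs, and carries a genus and a degree at each vertex. It is \emph{stable} if it is the dual graph of a stable map to $\PP^N$. The following definition adapts that of \cite{Sm}.

\begin{definition}\label{def:Z}
An \emph{extremal assignment} $\cZ$ for $(g,n,d)$ gives a set $\cZ(\Gamma)$ of vertices and edges of each stable graph $\Gamma$ with these invariants, subject to three conditions.
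\begin{enumerate}
\item Some vertex is not in $\cZ(\Gamma)$, and no vertex in $\cZ(\Gamma)$ has a leg.
\item The edges at a vertex in $\cZ(\Gamma)$ are in $\cZ(\Gamma)$.
\item If $\Gamma'\to\Gamma$ is an isomorphism or a contraction of edges, then a vertex or edge is in $\cZ(\Gamma)$ if and only if its preimage is contained in $\cZ(\Gamma')$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:Z}
(a) Let $\epsilon$ lie off the walls, with $2g-2+n+\epsilon d>0$. The assignment $\cZ_\epsilon$ selects the unmarked genus-zero trees of degree less than $1/\epsilon$ that are attached by one edge, together with that edge.

(b) For $g\ge2$ and $n=0$, the assignment $\cZ_{\rm DM}$ selects all edges and those vertices that are contracted when the domain curve is stabilized.

(c) For $n\geq1$, the largest assignment selects all edges and all unmarked vertices, whatever their genus and degree.
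\end{example}

A \emph{type} is a triple $b=(h,m,\ell)$ of nonnegative integers with $m\ge1$. Its \emph{weight} is $2h-2+m+3\ell$. It is \emph{stable} if its weight is positive. We call $(0,2,0)$ the \emph{node type}.

Singular quasimaps are defined in Section~\ref{sec:sq}. Such an object consists of a reduced curve, a torsion-free limit of principal $G$-bundles, and a section. It is a map from a twisted curve to $X$ away from finitely many points, called its \emph{defects}. Each defect has a type, formed by its genus, its number of branches and its length. This type is stable or is the node type.

The graph of a singular quasimap is obtained by replacing each defect of stable type by a vertex of that type, and each defect of node type by an edge. The quasimap is \emph{$\cZ$-stable} if this graph is stable and $\cZ$ selects exactly the vertices and edges that come from defects.

\begin{theorem}\label{thm:moduli}
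The $\cZ$-stable quasimaps form a proper Deligne--Mumford stack $Q^{\cZ}_{g,n}(X,d)$ with a virtual fundamental class. For $\cZ=\cZ_\epsilon$ these are the stack of $\epsilon$-stable quasimaps and its usual class.
\end{theorem}

For $\cZ_{\rm DM}$ the domain curves are Deligne--Mumford stable, and base points may lie at the nodes. For the largest assignment every component of the domain carries a marking.

\subsection{The $I$-functions}
Let $b=(h,m,\ell)$ be a stable type or the node type. Put $\Mb_b=\Mb_{h,m}(\PP^N,\ell)$ in the first case and $\Mb_b=\PP^N$ in the second. Let $Y_b\subset Y^m$ be the preimage of $\ev(\Mb_b)\subset(\PP^N)^m$.

The \emph{graph space} $QG_b$ is the stack of singular quasimaps of genus $h$ and degree $\ell$ with $m$ markings, such that every component is marked and every singular point is a defect. The cotangent lines at the markings give a map to $BT$, where $T=(\CC^*)^m$. We write $z_1,\dots,z_m$ for their Chern classes. Let $QG_b^0\subset QG_b$ be the locus where there is a defect of type $b$. It is closed, and it is proper over $Y_b\times BT$.

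\begin{definition}\label{def:I}
The \emph{$I$-function of type $b$} is the equivariant pushforward
\[
I_b=\ev_*[QG_b]^{\vir}\in A_*(Y_b)\otimes\mathbb Q(z_1,\dots,z_m).
\]
That is, $I_b=P^{-1}\ev_*a$, where $P(z)$ is a nonzero polynomial and $a$ is a class on $QG^0_b$ with image $P\cdot[QG_b]^{\vir}$. For stable $b$ this is a Laurent polynomial, and we put
\[
\mu_b(z_1,\dots,z_m)=[I_b]_+ ,
\]
the sum of the terms in which no variable has a negative exponent.
\end{definition}

These assertions are proved in Section~\ref{sec:res}. The classes $\mu_b$ do not depend on $\cZ$. For $(h,m)=(0,1)$ they are the coefficients of the usual series $[zI-z]_+$ (Section~\ref{sec:eps}).

\subsection{The wall-crossing formula}
A \emph{bipartite graph} has white vertices $v$ and black vertices $b$, and each edge joins the two colors. We require that some vertex be white, that all legs be at white vertices, and that each black vertex have stable type or node type. We use the same letter for a black vertex and its type. The graph is \emph{$\cZ$-admissible} if it is stable and the vertices in $\cZ(\Gamma)$ are exactly the black ones.

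Given classes at the vertices of $\Gamma$, we glue them by an operation $\Delta^!_\Gamma$. At each edge it is the Gysin pullback along $(\mathrm{id},\iota):Y\to Y\times Y$, multiplied by $\mathbf r$.

In general we have no contraction morphism out of the space of stable maps, so we describe directly the group in which the comparison is made. Put
\[
\Mb=\Mb_{g,n}(\PP^N,d)\times_{(\PP^N)^n}Y^n .
\]
For admissible $\Gamma$, let $\xi_\Gamma:\Mb_\Gamma\to\Mb$ be the gluing map. Let $\pi_\Gamma:\Mb_\Gamma\to O_\Gamma$ be the projection onto its image in the product of the white factors. Define
\[
A^{\cZ}_*=A_*(\Mb)\Big/\sum_\Gamma\xi_{\Gamma*}(\ker\pi_{\Gamma*}).
\]
Thus we forget the moduli of the contracted subcurves. The map $\xi_{\Gamma*}$ induces a map $c_{\Gamma*}:A_*(O_\Gamma)\to A_*^{\cZ}$. Replacing defects by stable maps gives a correspondence between $Q^{\cZ}_{g,n}(X,d)$ and $\Mb$. We will see that it induces a map $i_*:A_*(Q^{\cZ}_{g,n}(X,d))\to A_*^{\cZ}$.

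\begin{theorem}\label{thm:main}
For every extremal assignment $\cZ$, we have in $A_*^{\cZ}$
\begin{equation}\label{eq:main}
i_*[Q^{\cZ}_{g,n}(X,d)]^{\vir}
=\sum_{\Gamma}\frac{1}{|\Aut\Gamma|}\,c_{\Gamma*}\Delta_\Gamma^!
\Big(\prod_v[\Mb_v(X)]^{\vir}\times\prod_b\mu_b(-\psi)\Big).
\end{equation}
The sum is over the $\cZ$-admissible graphs, and $\Mb_v(X)$ is the stack of twisted stable maps with the invariants of $v$. The variable of $\mu_b$ at an edge is replaced by minus the $\psi$-class at the white end of that edge.
\end{theorem}

Here and below we suppress evident proper pushforwards. The classes $\psi_1,\dots,\psi_n$ act on $A_*^{\cZ}$, and evaluation maps this group to $A_*(Y^n)$. Hence \eqref{eq:main} gives a formula for all descendant invariants. The graph with one vertex contributes the Gromov--Witten invariant.

\subsection{The mirror theorem}
\begin{theorem}\label{thm:mirror}
For every stable type $(g,n,d)$,
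\begin{equation}\label{eq:mirror}
I_{g,n,d}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\ev_*\Delta^!_\Gamma
\Big(\prod_v\frac{[\Mb_v(X)]^{\vir}}{\prod_{\text{legs $i$ at $v$}}(z_i-\psi_i)}\times\prod_b\mu_b(-\psi)\Big).
\end{equation}
The sum is over the bipartite graphs with invariants $(g,n,d)$ in which every black vertex is stable and every white vertex has a leg. An unstable white vertex has one leg $i$ and one edge $e$. It is omitted from the product, its leg is moved to the adjacent black vertex, and $-\psi_e$ is replaced by $z_i$.
\end{theorem}

For $(g,n)=(0,1)$ this says that the $I$-function is the $J$-function evaluated at the mirror map; compare \cite[Theorem 1.12.2]{Zh}.

For the quintic and the assignment $\cZ_{\rm DM}$, formula \eqref{eq:main} is a Feynman sum of the kind predicted in \cite{BCOV}. Its propagator differs from that of Chang, Guo and Li \cite{CGL} by an explicit term. Their theorem then gives the following result, in which a virtual count plays the role of the holomorphic ambiguity.

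\begin{corollary}\label{cor:quintic}
Let $X$ be a smooth quintic threefold, let $g\geq2$, and put
$\mathsf F_g(q)=\sum_{d\ge0}\deg[Q^{\cZ_{\rm DM}}_{g,0}(X,d)]^{\vir}$.
Then $(1-5^5q)^{2g-2}\mathsf F_g(q)$ is a polynomial of degree at most $3g-3$.
\end{corollary}

\subsection{Idea of the proof}
We use no master space. Instead we drop the stability condition and prove one identity on an Artin stack. Each assignment $\cZ$ defines an open substack, on which that identity becomes \eqref{eq:main}.

The Artin stack is stratified by the types of the defects. Since unstable components are allowed, we can insert a rational bridge into every branch of every defect. The bridges bring a torus of automorphisms. Localization with respect to this torus assigns to each class a residue along each stratum, and these residues determine the class modulo the relations defining $A_*^{\cZ}$. The mechanism is that of Atiyah and Bott \cite{AB}: the Euler class of a stratum is not a zero divisor. Teleman \cite{Te} used it in a similar way on moduli of curves.

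By the splitting axiom, the residues of both sides of \eqref{eq:main} are products of local terms. These are the two sides of \eqref{eq:mirror}. By induction the local terms differ by a polynomial, and the definition of $\mu_b$ makes that polynomial zero.

\subsection{Conventions}
We use Kresch's Chow groups \cite{Kr} with rational coefficients. For a stack that is locally of finite type, we take the inverse limit over its open substacks of finite type. We exclude $(g,n,d)=(1,0,0)$, so that our stacks have affine stabilizers and proper morphisms between them are of Deligne--Mumford type.

By \cite[Appendix B]{BS}, such morphisms have pushforwards compatible with flat and Gysin pullbacks. The pushforward is surjective if the morphism is \cite[Proposition B.19]{BS}. For a proper surjection $p:\cR\to\cS$ we will use two facts.
\begin{itemize}
\item[(E)] Let $a\in A_*(\cS)$. A lift of $a$ over an open substack of $\cS$ extends to a lift of $a$. Indeed, any extension has an error supported on the complement, and the error can be lifted there.
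\item[(P)] Suppose that $\cS$ has a separated diagonal of finite type. If $\cR$ is proper over some base stack of $\cS$, then so is $\cS$. Indeed, the relative diagonal of $\cS$ is universally closed because its composite with $p$ is.
\end{itemize}

\section{Singular quasimaps and their virtual fundamental class}\label{sec:sq}

\subsection{The choice of a presentation}\label{sec:pres}
\begin{lemma}\label{lem:pres}
Without changing $[W/G]$ or its polarization, we may assume that $W=F^{-1}(0)$, where $F:V\to U$ is an equivariant polynomial map of $G$-modules and $\operatorname{codim}W=\dim U$. We may also assume that finitely many given line bundles on $[W/G]$ come from characters.
\end{lemma}
\begin{proof}
Embed $W$ in a $G$-module. Replace $W$ by the frame bundle of its normal bundle and of the given line bundles, and enlarge $G$ by the structure group. The class of the tangent complex in $K^G_0(W)$ now comes from a virtual $G$-module. The same is then true of the normal bundle $\mathcal N$ of any equivariant embedding of $W$ in a module $V_1$.

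Since $W$ is affine and $G$ is reductive, exact sequences of equivariant bundles split, and every such bundle is a summand of one coming from a module. Hence $\mathcal N\oplus V_2\cong U_1$ for some modules $V_2$ and $U_1$. This isomorphism lifts to an equivariant map $F_1:V_1\oplus V_2\to U_1$ vanishing on $W$. By Nakayama's lemma, $W$ is open and closed in $F_1^{-1}(0)$. Choose an invariant polynomial $e$ equal to $1$ on $W$ and to $0$ on the rest of $F_1^{-1}(0)$. Add a coordinate $y$ and put $F=(F_1,ye-1)$.
\end{proof}

Fix such a presentation and extend the $x_i$ to semi-invariants on $V$. Fix a faithful self-dual $G$-module $E$ having as summands $\CC$, $\CC_{\pm\theta}$, $V$, $U$, and characters that span the character group rationally. An \emph{operation} is an equivariant linear map $E^{\otimes j}\to E$ with $0\le j\le j_0$. We fix $j_0$ so large that the following hold.
\begin{enumerate}
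\item[(i)] The map $F$ and the $x_i$ have degree at most $j_0$, so they are given by operations.
\item[(ii)] The subgroup of $GL(E)$ preserving all operations is $G$.
\item[(iii)] There are invariant polynomials on $V\times E\times\CC_{-\theta}$ of degree at most $j_0$ with no common zero on $W^{\rm s}\times(E\setminus0)\times\{1\}$. They are homogeneous in each of the last two arguments, of positive degree in $E$.
\end{enumerate}
Condition (ii) can be achieved because a reductive group is the stabilizer of its invariant tensors \cite[Proposition 3.1]{De}. For (iii), note that all orbits in $\{w\in W:x_i(w)\ne0\}\times E$ are closed. Invariant functions therefore separate the zero section from any point outside it. Take their homogeneous parts, clear denominators, and extend them to $V$.

\subsection{Singular bundles}
A \emph{curve} is a connected, reduced, proper Deligne--Mumford stack of dimension one, with $n$ markings and a chosen set of nodes called \emph{white}. It is a balanced twisted curve near the markings and the white nodes, and a scheme elsewhere. In a family, the white nodes form an open and closed subset of the relative singular locus. Curves form an algebraic stack. For coarse curves see \cite[Appendix B]{Sm}; the description of twisted structures in \cite{Ol} is local at the nodes and markings.

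Let $\mathfrak T$ be the algebraic stack of curves $C$ with a torsion-free sheaf $\cE$ of rank $\dim E$, and with homomorphisms $\cE^{\otimes j}\to\cE$ depending linearly on the operations. In families $\cE$ is flat. A principal $G$-bundle gives such data. We call $\cE$ \emph{regular} at a point if it comes from a $G$-bundle near that point. By (ii), this bundle is unique.

Take the reduced closure in $\mathfrak T$ of the locus of $G$-bundles on smooth curves. On its universal curve regularity is an open condition, because the $GL(E)$-orbit of the system of operations is open in its closure. Let $\fB$ be the open part of this closure where $\cE$ is regular at the generic points, the markings and the white nodes, and where the resulting map to $BG$ is representable. Its objects are called \emph{singular bundles}. Every $\CC$-point of $\fB$ has a \emph{smoothing}: a deformation over $\CC[[u]]$ whose generic fiber is a $G$-bundle on a smooth curve.

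All identities among operations hold on $\fB$. Thus the summands of $E$ give flat summands of $\cE$. We write $\mathcal V,\mathcal U,\cL$ for those given by $V,U,\CC_\theta$. The degree of a summand is its degree on a smoothing, and it is locally constant by Riemann--Roch. This defines the curve class. The stack $\fB$ is locally equidimensional, since the dimension of the stack of bundles depends only on the genus and the monodromies at the markings.

We will repeatedly use the following fact.
\begin{itemize}
\item[(H)] On a family of reduced curves over a discrete valuation ring, a flat sheaf with torsion-free fibers has depth two at the closed points. It is therefore the direct image of its restriction to the complement of finitely many closed points.
\end{itemize}
A $G$-bundle extends across a regular point of a surface \cite[Lemma 4.3.2]{CKM}. Applying this and (H) to a smoothing shows that a singular bundle is regular at every smooth point of the curve.

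\begin{lemma}\label{lem:local}
Let $(C,\cE)\in\mathfrak T(\CC)$ be regular at the generic points, the markings and the white nodes. It has a smoothing if and only if each connected component of its normalization at a given set of white nodes has one.
\end{lemma}
\begin{proof}
Call a point bad if $\cE$ is not regular there, or if it is a singular point other than a white node. Choose a dense affine open subset $C_1$ containing the bad points, but no marking or white node. It is also an open subset of the partial normalization. Each of the two curves is covered by $C_1$ and an open subset $C_2$ that has affine coarse space and no bad points.

A smoothing of one curve restricts to a formal deformation of $(C_1,\cE)$. On the open subset $C_2$ of the other curve, choose a formal deformation with $G$-bundle that smooths all nodes. The intersection $C_1\cap C_2$ is a smooth affine curve with a $G$-bundle, so the two deformations are isomorphic there. Glue them and apply Grothendieck's existence theorem. The result is a smoothing, as one checks on completed local rings.
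\end{proof}

\subsection{Singular quasimaps}
\begin{definition}
A \emph{singular quasimap} is a singular bundle with a section $s\in H^0(C,\mathcal V)$ such that $F(s)=0$ in $H^0(C,\mathcal U)$, and such that $s$ takes values in $W^{\rm s}$ at the generic points, the markings and the white nodes. We write $\fQ=\fQ_{g,n,d}$ for their stack.
\end{definition}

Put $\sigma_i=x_i(s)\in H^0(C,\cL)$. For a point $y$ of the coarse curve $\underline C$, let $m(y)$ be its number of branches and $\delta(y)$ its $\delta$-invariant. Define
\[
h(y)=\delta(y)-m(y)+1,\qquad \ell(y)=\operatorname{length}_y(\cL/\sigma\cO),
\]
where $\sigma$ is a general linear combination of the $\sigma_i$. The \emph{defects} are the points with $\ell(y)>0$ and the singular points that are not white nodes. The type of a defect is $(h(y),m(y),\ell(y))$. Away from the defects, the data are a representable map from a twisted curve to $X$.

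\begin{lemma}\label{lem:node}
Let $y$ be a defect of node type, and choose a smoothing of the singular bundle. After a balanced twisting at $y$, the $G$-bundle on the smoothing and the map from the special fiber to $X$ both extend over $y$.
\end{lemma}
\begin{proof}
Let $S$ be the henselization of the total space at $y$, and lift $s$ to a section $\tilde s$ of $\mathcal V$ on $S$. For a general linear combination $x$ of the $x_i$, the section $x(\tilde s)$ generates $\cL$. We obtain a map $S\setminus y\to[V_x/G]$, where $V_x=\{x\ne0\}$. Since $S$ is normal, the map to the affine quotient of $V_x$ extends over $y$. It sends the special fiber into $\underline X$, hence all of $S$ into the open subset $V^{\rm s}/G$.

Now $S$ is the quotient of $\{x'y'=u\}$ by a balanced action of a cyclic group. On this cover the map to $[V^{\rm s}/G]$ extends uniquely, by the purity lemma \cite[Lemma 2.4.1]{AV}. It descends to the quotient stack, and we pass to the relative coarse space. The special fiber maps into the closed substack $X$.
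\end{proof}

\begin{lemma}\label{lem:bounded}
The open substack of $\fQ$ where the curve has at most $k$ components is of finite type.
\end{lemma}
\begin{proof}
The coarse curves are bounded \cite[Appendix B]{Sm}, and representability bounds the twisting. Let $D$ be a component of the normalization. Let $\cE_D$ be the pullback of $\cE$ to $D$ modulo torsion, and let $M_D$ be its summand given by $\CC_{-\theta}$. The operations act on $\cE_D$.

The conductor bounds the colength of $\cE\subset\bigoplus_D\cE_D$. We have $\deg\cE=0$, since $E$ is self-dual. Hence $\sum\deg\cE_D$ is bounded, and likewise $\sum\deg M_D$. Pairing with some $\sigma_i$ embeds $M_D$ in $\cO_D$. Thus each $\deg M_D$ is nonpositive, and so each is bounded.

Let $A\subset\cE_D$ be a line subbundle. By (iii) there is a nonzero map $A^j\otimes M_D^a\to\cO_D$ with $1\le j\le j_0$ and $0\le a\le j_0$. Therefore $\deg A$ is bounded above. It follows that the degrees of the $\cE_D$ are bounded above, hence bounded, and that the $\cE_D$ form a bounded family. Then so do the sheaves $\cE$. The operations and the section vary in schemes of finite type.
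\end{proof}

\subsection{The virtual fundamental class}
Let $\pi$ denote the universal curve. By flatness, $R\pi_*\mathcal V$ and $R\pi_*\mathcal U$ are perfect complexes on $\fB$ in degrees $0$ and $1$. The operations representing $F$ induce a morphism between their derived total spaces, and $\fQ$ is open in the truncation of its derived zero fiber. By \cite{STV}, the morphism $\fQ\to\fB$ has an obstruction theory dual to
\[
R\pi_*\big[\mathcal V\xrightarrow{\ dF(s)\ }\mathcal U\big].
\]
The differential $dF$ is surjective along $W^{\rm s}$. So on each fiber the cokernel of $dF(s)$ has finite support, and the second hypercohomology vanishes. The obstruction theory is therefore perfect. We define $[\fQ]^{\vir}$ as the virtual pullback \cite{Ma1} of $[\fB]$. Where all singular points are white nodes, this is the class of \cite{CKM,CCK}.

Consider the stack of singular quasimaps with a labeled collection of white nodes of the coarse curve, each with ordered branches. \'Etale locally it is cut out of $\fQ$ by the smoothing parameters of these nodes. We write $\cut^!$ for the resulting Gysin map. It depends only on a neighborhood of the nodes, and we use the same notation for other families of curves.

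\begin{lemma}\label{lem:split}
On the locus where cutting the nodes gives a graph $\Gamma$, the class $\cut^![\fQ]^{\vir}$ is obtained by applying $\Delta^!_\Gamma$ to the product of the virtual classes of the pieces.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local}, the corresponding locus over $\fB$ consists of arbitrary singular bundles on the pieces, glued at the nodes. Its generic points are thus $G$-bundles on curves with no other singularities. So it has the expected codimension, and $\cut^![\fB]$ can be computed on twisted nodal curves. There it is the reduced fundamental class times the product of the orders of the nodes.

Near the nodes, a singular quasimap is a map from a twisted curve to $X$. The comparison of obstruction theories through the normalization sequence is therefore the one in \cite[Proposition 5.3.1]{AGV}.
\end{proof}

\section{Colored maps and the properness of the moduli}

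\subsection{Colored maps}
A \emph{coloring} of a prestable map $f:\Sigma\to\PP^N$ makes each component and each node white or black. We require that:
\begin{itemize}
\item some component is white, and all markings lie on white components;
\item the black components are stable, and all nodes on them are black.
\end{itemize}
In a family, the white nodes form an open and closed subset of the singular locus. \'Etale locally on the base, the white components are those met by a given set of sections through the smooth locus. Thus a component or node of a generic fiber is black if and only if its whole limit is black. This is a variant of Costello's semigroup-valued curves \cite{Co}.

Colorings form a constructible \'etale sheaf. Hence the stack of colored maps is \'etale and representable over the stack of prestable maps. Let $\fM=\fM_{g,n,d}$ be its base change along $Y^n\to(\PP^N)^n$. The open substack $\fM^k$ with at most $k$ white components is of finite type.

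Let $\fK$ be the stack of twisted prestable maps to $X$ with a coloring of the coarse map. It has the usual virtual class, which satisfies the splitting axiom at nodes of either color. The morphism $\fK\to\fM$ is proper by \cite[Theorem 1.4.1]{AV}, applied after locally adding markings.

\subsection{Fillings}
A \emph{filling} of a singular quasimap is a stable map $(\phi,f):\Sigma\to\underline C\times\PP^N$, preserving the markings, with the following properties.
\begin{enumerate}
\item The map $\phi$ is an isomorphism over a dense open subset, on which $f=[\sigma_0:\dots:\sigma_N]$.
\item Each fiber $\phi^{-1}(y)$ is connected, of genus $h(y)$ and of degree $\ell(y)$.
\end{enumerate}
A point has genus and degree zero. By stability, $\phi$ is an isomorphism away from the defects. Making the preimages of the defects black gives a colored map. The definition involves only the pointed curve $\underline C$, the sheaf $\cL$ and the sections $\sigma_i$, and so does the next lemma.

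\begin{lemma}\label{lem:special}
Consider a family $(\underline C,\cL,\sigma_i)$ over a complete discrete valuation ring $R$ with algebraically closed residue field, such that the $\sigma_i$ generically generate $\cL$ on both fibers. Let $(\phi,f)$ be a family of stable maps to $\underline C\times\PP^N$. If its generic fiber is a filling, then so is its special fiber.
\end{lemma}
\begin{proof}
The equation of cycles $\phi_*[\Sigma]=[\underline C]$ specializes, and this gives (1).

Let $y$ be a closed point of the special fiber, and let $S$ be the henselization of $\underline C$ at $y$. It has depth two, so $S\setminus y$ is connected \cite{Ha}. Over $S\setminus y$ the map $\phi$ is proper with connected fibers. Hence the preimage of $S\setminus y$ is connected. By flatness it is dense in the preimage of $S$. Since $S$ is henselian, it follows that $\phi^{-1}(y)$ is connected.

The cone of $\cO_{\underline C}\to R\phi_*\cO_\Sigma$ commutes with base change, and its support is finite over $R$. On either fiber, its Euler characteristic at a point $y'$ is $h(y')$ minus the genus of $\phi^{-1}(y')$. The value at $y$ is the sum of the values at the points specializing to $y$. Hence it is zero.

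Finally, let $\sigma$ be a general linear form. The sheaf $\cL/\sigma\cO$ and the divisor of $f^*\sigma$ are finite and flat over $R$. On either fiber, the length of $\cL/\sigma\cO$ at $y'$ is $\ell(y')$ plus the orders of $f^*\sigma$ along the branches at $y'$. The condition on degrees therefore says that $\phi_*\operatorname{div}(f^*\sigma)=[\cL/\sigma\cO]$. This equation specializes.
\end{proof}

Fillings form a constructible subset of the relative stack of stable maps over $\fQ$. By Lemma~\ref{lem:special} this subset is closed. We give it the reduced structure and call it $\fR$. There are morphisms
\[
\fQ\xleftarrow{\ p\ }\fR\xrightarrow{\ p'\ }\fM .
\]

\subsection{The properness of the correspondence}
\begin{proposition}\label{prop:corr}
The morphisms $p$ and $p'$ are proper, and $p$ is surjective.
\end{proposition}
\begin{proof}
The morphism $p$ is proper by construction.

\emph{Surjectivity of $p$.} Take a singular quasimap and a smoothing of its singular bundle. Choose a sufficiently ample effective divisor $A$ on the smoothing, away from the defects. Then the $\sigma_i$ lift to sections of $\cL(A)$. The generic fiber is smooth, and we fill it by attaching a rational tail at each base point. Take the stable limit and apply Lemma~\ref{lem:special}. The fibers of the limit over the original defects have the required types and attaching points. Gluing them to the normalization of $\underline C$ at the defects gives a filling.

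By Lemma~\ref{lem:bounded}, $p'$ is of finite type. We verify the valuative criterion. Let $R$ be as above, with fraction field $K$; we allow finite extensions. Suppose we have a colored map $(\Sigma,f)$ over $R$, with black locus $Z$, and a lift $(C_K,\cE_K,s_K,\phi_K)$ of its generic fiber to $\fR$.

\emph{The curve.} Let $A\subset\Sigma\setminus Z$ be a union of disjoint sections through the smooth locus, meeting every white component of the special fiber. Let $\mathcal J$ be a power of the ideal of $Z$, so high that sections of $\mathcal J_K$ descend to $\underline C_K$. The maps
\[
H^1(\mathcal J((a-1)A))\longrightarrow H^1(\mathcal J(aA))
\]
are surjections of noetherian modules, so they are bijective for large $a$. Hence some section of $\mathcal J(aA)$ has a pole of order exactly $a$ all along $A$. It defines a map $t:\Sigma\to\PP^1_R$ that sends $Z$ to $0$ and contracts no white component. On the generic fiber, $t$ factors through a finite map $\underline C_K\to\PP^1_K$.

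Let $o$ be the point $0$ of the special fiber of $\PP^1_R$. The schemes $\underline C_K$ and $\{t\neq0\}\subset\Sigma$ glue to a finite flat cover of $\PP^1_R\setminus o$. A vector bundle extends uniquely across a regular point of a surface. So this cover extends uniquely to a finite flat cover $\underline C\to\PP^1_R$. Its special fiber is generically reduced and has no embedded points, so it is reduced.

Since $\Sigma$ has reduced special fiber, $\cO_\Sigma$ is integrally closed in $\cO_\Sigma\otimes K$. Therefore $\phi_K$ extends to $\phi:\Sigma\to\underline C$. After henselization at $o$, each isolated point of $t^{-1}(o)$ lies on a piece of $\Sigma$ that is finite and flat over the base. By the uniqueness above, this is also a piece of $\underline C$. Thus $\phi$ is an open immersion on $\Sigma\setminus Z$.

\emph{The bundle and the section.} Normalize $C_K$ at its defects and mark the branches. After twisting at the new markings, the map to $X$ extends over them \cite[Lemma 2.5]{CCK}. We obtain twisted prestable maps, whose coarse maps extend over $R$ as pieces of $(\Sigma,f)$. By \cite{AV} the twisted maps extend as well. This gives a twisted structure on $\Sigma\setminus Z$ and a map from it to $X$. We transfer the twisted structure and the white nodes to $\underline C$, and call the result $C$.

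Now $\cE$ and $s$ are defined away from finitely many closed points of $C$. Extend $\cE$ by direct image. Pushing forward along $t$ shows, as before, that the extension is coherent and flat with torsion-free fibers. The operations and the section extend, and $F(s)=0$. The family lies in $\fB$ because its generic fiber does. By Lemma~\ref{lem:special}, $(\phi,f)$ is a filling of it, and the induced coloring is the given one.

\emph{Uniqueness.} The coarse curve of any other extension agrees with $\underline C$ away from finitely many closed points. By (H), $t$ extends to a finite flat map on it, so it equals $\underline C$. A representable twisted lift of $\Sigma\setminus Z$ is finite over $(\Sigma\setminus Z)\times_{\underline X}X$ and has depth two. It is therefore determined by its restriction to the generic fiber and to the generic points of the special fiber. There it is unique because $X$ is separated. Finally, (H) determines $\cE$, the operations and $s$.
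\end{proof}

\subsection{Proof of Theorem~\ref{thm:moduli}}
By Definition~\ref{def:Z}, an extremal assignment is a coloring of the universal stable map. A section of a representable \'etale morphism is an open immersion. So $\cZ$ identifies $\Mb$ with an open substack of $\fM$.

The dual graph of any filling contracts to the graph of the singular quasimap. By condition (3), the quasimap is $\cZ$-stable if and only if one of its fillings lies in $\Mb$, and then all of them do. Thus
\[
p^{-1}\big(Q^{\cZ}_{g,n}(X,d)\big)=p'^{-1}(\Mb).
\]
By Proposition~\ref{prop:corr} and (P), the substack $Q^{\cZ}_{g,n}(X,d)\subset\fQ$ is open and proper. Its stabilizers are affine and proper, so it is Deligne--Mumford. Its virtual class is the restriction of $[\fQ]^{\vir}$.

For $\cZ_\epsilon$, all nodes are white and the defects are smooth base points of length less than $1/\epsilon$. The remaining conditions say that rational tails have degree greater than $1/\epsilon$ and that components of degree zero are stable. This is $\epsilon$-stability. \qed

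\section{Residues along the strata}\label{sec:res}

\subsection{The strata}
Let $\Gamma$ be a bipartite graph. Let $\fM_\Gamma$ be the stack of colored maps cut along black nodes according to $\Gamma$, such that the pieces at black vertices are entirely black and the pieces at white vertices are not. The piece at a vertex of node type is a single node. These conditions are open and closed on the source of the usual gluing morphism. Hence $\xi_\Gamma:\fM_\Gamma\to\fM$ is finite.

The pieces at white vertices are colored maps with extra \emph{free} markings, which may lie on black components. Forgetting the other pieces gives a proper surjection $\pi_\Gamma:\fM_\Gamma\to\fO_\Gamma$ onto a closed substack of the product of their moduli. A superscript $k$ restricts to at most $k$ white components in total. A superscript $\circ$ means that the pieces at white vertices are entirely white, nodes included. Put
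\[
K^k=\sum_\Gamma\xi_{\Gamma*}\ker\big(A_*(\fM_\Gamma^k)\to A_*(\fO^k_\Gamma)\big)\subset A_*(\fM^k).
\]

The \emph{size} of a colored map is the pair $(w,\nu)\in\mathbb N^2$. Here $w$ is the degree of $\omega_\Sigma\otimes f^*\cO(3)$ on the black components, and $\nu$ is the number of black nodes that lie on no black component. We order sizes lexicographically. Each black component contributes positively to $w$, so the size cannot increase under generization. Hence the substacks $\fM_{<\tau}$ and $\fM_{\le\tau}$, defined by bounding the size, are open.

A stable type $b$ of weight $w$ has size $|b|=(w,0)$, and the node type has size $(0,1)$. Put $|\Gamma|=\sum_b|b|$. The locus of size exactly $\tau$ is the union of the images of the $\fM_\Gamma^\circ$ with $|\Gamma|=\tau$. For these graphs $\fM_\Gamma^\circ=\xi_\Gamma^{-1}(\fM_{\le\tau})$.

\subsection{Local models and residues}
For $b=(h,m,\ell)$, let $\fH_b\subset\fM_{h,m,\ell}$ be the open substack where all nodes are black and every white component is marked. Then $p'^{-1}(\fH_b)=p^{-1}(QG_b)$. The only possible unstable components are rational bridges of degree zero carrying a marking.

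Stabilization and the cotangent lines at the markings make $\fH_b$ a vector bundle over $\Mb_b^Y\times BT$, where $\Mb_b^Y=\Mb_b\times_{(\PP^N)^m}Y^m$. Its coordinates are the smoothing parameters of the nodes on the bridges. Its Euler class is
\[
\prod_{i=1}^m(z_i-\psi_i)\quad\text{for stable $b$},\qquad z_1+z_2\quad\text{for the node type}.
\]
On the zero section there are $m$ bridges and the size is $|b|$. Off the zero section the size is smaller.

For a bipartite graph $\Gamma$, let $\fH_\Gamma$ be the stack of colored maps cut along \emph{white} nodes according to $\Gamma$, with the following conditions. The pieces at white vertices are entirely white. The piece at a black vertex $b$ satisfies the conditions defining $\fH_b$. Then $\fH_\Gamma$ is a vector bundle over $\fM^\circ_\Gamma\times BT$, where $T$ now has one factor for each edge. Its Euler class is the product of those above.

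In both cases we have a vector bundle $\fH\to M\times BT$ and a proper map $\pi:M\to O$, namely $\Mb_b^Y\to Y_b$ or $\fM_\Gamma^\circ\to\fO_\Gamma^\circ$. The $\psi$-classes in $e(\fH)$ are nilpotent, because $\Mb_b$ has a projective coarse space. So $e(\fH)$ divides a nonzero polynomial in $z$, which is a monomial if there is no node type. For $\alpha\in A_*(\fH)$ define
\[
\res\alpha=\pi_*\frac{0^*\alpha}{e(\fH)}\in A_*(O)\otimes\mathbb Q(z).
\]
For a class $\alpha$ on $\fM_b$ we put $\res_b\alpha=\res(\alpha|_{\fH_b})$. For a class $\alpha$ on $\fM$ we put $\res_\Gamma\alpha=\res(\cut^!\alpha)$. If $\Gamma$ has $e$ edges, the restriction of $\res_\Gamma\alpha$ to $\fO_\Gamma^{\circ,k}$ depends only on $\alpha|_{\fM^{k+e}}$.

\begin{lemma}\label{lem:descent}
Let $\cS\xleftarrow{p}\cR\xrightarrow{p'}\fH$ be proper morphisms over $O\times BT$, with $p$ surjective. Suppose that the preimage of the zero section is $p^{-1}(\cS^0)$ for a closed substack $\cS^0\subset\cS$. Let $\zeta\in A_*(\cR)$.
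\begin{enumerate}
\item If $p_*\zeta=0$, then $\res(p'_*\zeta)=0$.
\item For some nonzero polynomial $P(z)$, the class $P\,p_*\zeta$ is the image of a class $a$ on $\cS^0$. For any such $P$ and $a$, the pushforward of $a$ to $O\times BT$ is $P\res(p'_*\zeta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $k\geq1$. Multiply the three stacks by $[\mathbb A^k/\CC^*]$, the total space of $\cO(1)^{\oplus k}$ over $B\CC^*$. Remove the part lying over both the origin of $\mathbb A^k$ and the zero section, or $\cS^0$. Call the results $\cS_k,\cR_k,\fH_k$. Map them to $O\times BT$ after tensoring each of the line bundles that define the map to $BT$ with $\cO(-1)$.

Then $\fH_k$ is a weighted projective bundle over $M\times BT$. So $\fH_k$ and $\cR_k$ are proper over $O\times BT$, and by (P) so is $\cS_k$. Put $u=c_1(\cO(1))$. Computing through $\cS_k$, we see that the pushforward of $u^j\zeta$ from $\cR_k$ to $O\times BT$ is zero. Computing through $\fH_k$, the same pushforward is the coefficient of $u^{-1}$ in the expansion at $u=\infty$ of
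\[
u^{j-k}\res(p'_*\zeta)(z+u).
\]
As $j$ and $k$ vary, this gives every coefficient of the expansion of $\res(p'_*\zeta)(z+u)$. Hence the residue vanishes.

(2) The stack $\cS^0$ is proper over $O\times BT$ by (P). The class $e(\fH)\zeta$ is supported on the preimage of the zero section, which gives the existence of $P$ and $a$. Given any $P$ and $a$, lift $a$ to a class $\tilde a$ on $p^{-1}(\cS^0)$. The residue of $p'_*\tilde a$ is the pushforward of $a$, by the self-intersection formula. Now apply (1) to $P\zeta-\tilde a$.
\end{proof}

Write $\fK_v^\circ$ for the stack of entirely white twisted maps with the invariants of $v$.

\begin{corollary}\label{cor:res}
\begin{enumerate}
\item The residues of a class in $K^k$ vanish wherever they are defined.
\item If $\zeta\in A_*(\fR)$ and $p_*\zeta=0$, then all residues of $p'_*\zeta$ vanish.
\item Definition~\ref{def:I} makes sense. If $p_*\zeta=[\fQ]^{\vir}$, then $\res_b(p'_*\zeta)=I_b$ and
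\[
\res_\Gamma(p'_*\zeta)=\Delta_\Gamma^!\Big(\prod_v[\fK_v^\circ]^{\vir}\times\prod_bI_b\Big).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Consider either of the correspondences
\[
\fO_{\Gamma'}\leftarrow\fM_{\Gamma'}\to\fM,\qquad\fQ\leftarrow\fR\to\fM .
\]
In both, the object on the left determines the white part of the colored map and the types of the connected components of its black locus. In particular it determines the white nodes and their smoothing parameters. Suppose that we cut at some white nodes. The object on the left then determines whether the result lies in $\fH$, whether it lies in the zero section, and its image in $O\times BT$.

So cutting at white nodes, restricting to an open substack and taking reduced structures gives a diagram as in Lemma~\ref{lem:descent}. Its pushforwards commute with $\cut^!$. This proves (1), (2) and the assertions about $I_b$.

For the last formula, choose $P_b$ and $a_b$ as in Definition~\ref{def:I}. By Lemma~\ref{lem:split}, $(\prod_b P_b)\cut^![\fQ]^{\vir}$ is the image of $\Delta_\Gamma^!(\prod_v[\fK_v^\circ]^{\vir}\times\prod_b a_b)$. Apply Lemma~\ref{lem:descent}(2).
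\end{proof}

\subsection{Residues determine a class}
\begin{proposition}\label{prop:detect}
Let $\tau\in\mathbb N^2\cup\{\infty\}$ and $\alpha\in A_*(\fM)$. Suppose that $\res_\Gamma\alpha=0$ whenever $|\Gamma|<\tau$. Then for every $k$ there is $\kappa\in K^k$ such that $\alpha-\kappa$ vanishes on $\fM^k_{<\tau}$.
\end{proposition}
\begin{proof}
We use induction on $\tau$, for all $k$ at once. Fix $k$. Only finitely many sizes occur on $\fM^k$. Let $\sigma$ be the largest one below $\tau$; if there is none, there is nothing to prove. Choose $k'\ge k$ so that $k'-k$ bounds the number of edges of every $\Gamma$ with $\fM_\Gamma^{\circ,k}\ne\emptyset$.

By induction, after subtracting an element of $K^{k'}$, we may assume that $\alpha$ vanishes on $\fM^{k'}_{<\sigma}$. By Corollary~\ref{cor:res}(1), this does not change the residues on the stacks $\fO_\Gamma^{\circ,k}$. By excision,
\[
\alpha=\sum_{|\Gamma|=\sigma}\xi_{\Gamma*}a_\Gamma\quad\text{on }\fM^{k'}_{\le\sigma},\qquad a_\Gamma\in A_*(\fM^{\circ,k'}_\Gamma).
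\]
Averaging, we take $a_\Gamma$ to be invariant under $\Aut\Gamma$.

Fix $\Gamma$ of size $\sigma$. Let $j:\fM^\circ_\Gamma\times BT\to\fM_\Gamma^\circ$ insert a white bridge of degree zero at each edge, joined to the white piece by a white node. The stack $\fH_\Gamma$ maps to $\fM_{\le\sigma}$. Its fiber product with $\fM^\circ_{\Gamma'}$ is empty for any other graph $\Gamma'$ of size $\sigma$. For $\Gamma'=\Gamma$ the fiber product consists of $|\Aut\Gamma|$ copies of the zero section, each mapping by $j$ followed by an automorphism. Therefore
\[
\res_\Gamma\alpha=|\Aut\Gamma|\,\pi_{\Gamma*}j^!a_\Gamma\in A_*(\fO_\Gamma^{\circ,k})[z].
\]

We claim that $a_\Gamma$ can be recovered from $j^!a_\Gamma$. Let $\mathcal N\to\fM^{\circ,k}_\Gamma\times BT$ be the sum of the lines of smoothing parameters of the new white nodes. Their Chern classes are $-z_e-\psi_e$, with $\psi_e$ taken on the white piece. Blowing up each attaching section over the zero locus of its parameter defines an \'etale map $\rho:\mathcal N\to\fM^{\circ,k'}_\Gamma$. On the zero section $\rho$ is $j$. On the open substack where no parameter vanishes, $\rho$ is an isomorphism onto $\fM_\Gamma^{\circ,k}$, and $z_e=-\psi_e$ there. By homotopy invariance, $\rho^*a_\Gamma$ is the pullback of $j^!a_\Gamma$. Hence
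\[
a_\Gamma=(j^!a_\Gamma)|_{z_e=-\psi_e}\quad\text{on }\fM_\Gamma^{\circ,k}.
\]

The $\psi_e$ are pulled back from $\fO_\Gamma$, and the residue is zero. It follows that $\pi_{\Gamma*}a_\Gamma=0$ on $\fO_\Gamma^{\circ,k}$. By (E), the restriction of $a_\Gamma$ to $\fM_\Gamma^{\circ,k}$ extends to a class on $\fM^k_\Gamma$ in the kernel of $\pi_{\Gamma*}$. The sum of the images of these classes lies in $K^k$. It agrees with $\alpha$ on $\fM^k_{\le\sigma}=\fM^k_{<\tau}$.
\end{proof}

\section{The wall-crossing formula}

\subsection{The graph sum on the Artin stack}
For each stable type $b$, lift $\mu_b$ to a class $\tilde\mu_b\in A_*(\Mb_b^Y)[z]$ that is invariant under permutations of the markings. Let $\fK_v$ be the stack of colored twisted maps at a white vertex $v$, with a free marking for each edge. For every $(g,n,d)$ define
\[
\Theta=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\Delta_\Gamma^!\Big(\prod_v[\fK_v]^{\vir}\times\prod_b\tilde\mu_b(-\psi)\Big)\in A_*(\fM).
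\]
The sum is over the bipartite graphs whose black vertices are stable. It is finite on each $\fM^k$. Put $J_b=\res_b\Theta$.

\begin{lemma}\label{lem:theta}
For every bipartite graph $\Gamma$,
\[
\res_\Gamma\Theta=\Delta^!_\Gamma\Big(\prod_v[\fK_v^\circ]^{\vir}\times\prod_bJ_b\Big).
\]
For stable $b$, the class $J_b$ is the right side of \eqref{eq:mirror}, and $[J_b]_+=\mu_b$.
\end{lemma}
\begin{proof}
In each term of $\Theta$, the white nodes lie on the pieces at white vertices. Cutting there splits the classes $[\fK_v]^{\vir}$ and preserves the $\psi$-classes at the free markings. Each resulting piece still has a white component. Moreover, a graph together with such a cut amounts to one graph for each piece, and this is an equivalence of groupoids. Hence $\Theta$ satisfies the splitting rule of Lemma~\ref{lem:split}. On the entirely white locus only the graph with one vertex contributes. This proves the first formula.

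Now restrict $\Theta$ to $\fH_b$, with $b$ stable. Only the graphs in which every white vertex has a leg contribute. For such a graph, $\xi_\Gamma^{-1}(\fH_b)$ is a vector bundle over the product of $BT$ with the corresponding stratum of $\Mb_b^Y$. It is the subbundle of the pullback of $\fH_b$ spanned by the coordinates of the legs at stable white vertices. By the excess intersection formula, only these legs contribute a factor $(z_i-\psi_i)^{-1}$ to the residue.

Consider the stack of twisted maps of degree zero from an irreducible two-pointed rational curve, with one coarse cotangent line trivialized. It is unobstructed and has degree $1/\mathbf r$ over $Y$. This cancels the factor $\mathbf r$ in $\Delta^!$, so gluing such a bridge acts as the identity. By the splitting axiom, a stable white vertex therefore contributes $[\Mb_v(X)]^{\vir}$ on the zero section. An unstable white vertex is a single bridge, on which $\psi_e=-z_i$. This gives the right side of \eqref{eq:mirror}.

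A term with a stable white vertex contains only negative powers of some $z_i$. There is exactly one other term, and it is $\mu_b(z)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mirror}}
For every $(g,n,d)$, use (E) to choose $\zeta\in A_*(\fR)$ with $p_*\zeta=[\fQ]^{\vir}$, and put
\[
\alpha=p'_*\zeta-\Theta\in A_*(\fM).
\]
We prove that $I_b=J_b$ for every stable type and for the node type, by induction on $|b|$.

Suppose that this holds for all smaller sizes, and work on $\fM_b$. By Corollary~\ref{cor:res}(3) and Lemma~\ref{lem:theta}, we have $\res_\Gamma\alpha=0$ whenever $|\Gamma|<|b|$. Choose $k$ with $\fH_b\subset\fM^k$. By Proposition~\ref{prop:detect}, there is $\kappa\in K^k$ such that $\alpha-\kappa$ vanishes on the complement of the zero section of $\fH_b$. So $\alpha-\kappa$ is pushed forward from the zero section, and its residue is a polynomial. The residue of $\kappa$ is zero. Therefore
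\[
I_b-J_b\in A_*(Y_b)[z].
\]

If $b$ is stable, then $[I_b]_+=\mu_b=[J_b]_+$, so $I_b=J_b$.

Let $b$ be the node type. By Lemma~\ref{lem:node}, each point of $QG_b$ has the discrete invariants of a twisted map of degree zero from a two-pointed rational curve. So its evaluations lie in components $Y_1$ and $\iota Y_1$ of $Y$. Give $z_i$ dimension $-1$. The parts of $I_b$ and $J_b$ over $Y_1\times\iota Y_1$ then have the virtual dimension of such maps with two tangent vectors, which is $\dim Y_1+1$. The corresponding part of $Y_b$ is quasi-finite over $Y_1$. A polynomial class on it has dimension at most $\dim Y_1$. Hence $I_b=J_b$ in this case too. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Since $I_b=J_b$ for all $b$, every residue $\res_\Gamma\alpha$ vanishes. Proposition~\ref{prop:detect} with $\tau=\infty$ gives
\begin{equation}\label{eq:universal}
p'_*\zeta\equiv\Theta\pmod{K^k}\qquad\text{on $\fM^k$, for every }k .
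\end{equation}
We restrict this to the open substack $\Mb\subset\fM^k$ defined by $\cZ$, for large $k$.

In the definition of $K^k$, the vertices of node type are redundant. Indeed, gluing the adjacent white pieces at those nodes carries $\ker\pi_{\Gamma*}$ into the kernel for a graph without such vertices. So let $\Gamma$ have stable black vertices. By Definition~\ref{def:Z}(3), the stack $\xi_\Gamma^{-1}(\Mb)$ is empty unless $\Gamma$ is admissible. If $\Gamma$ is admissible, then $\pi_\Gamma$ restricts to $\Mb_\Gamma\to O_\Gamma$. Thus $K^k$ maps to zero in $A_*^{\cZ}$, and $\Theta$ maps to the right side of \eqref{eq:main}.

Define $i_*$ by lifting a class along $p$ and pushing the lift forward along $p'$. The difference of two lifts extends, by (E), to a class on $\fR$ in the kernel of $p_*$. By Corollary~\ref{cor:res}(2) and Proposition~\ref{prop:detect}, its image lies in $K^k$. Hence $i_*$ is well defined, and \eqref{eq:universal} restricts to \eqref{eq:main}. \qed

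\subsection{The case of rational tails}\label{sec:eps}
For $b=(0,1,\ell)$, the $T$-torsor over $QG_b$ parametrizes quasimaps from $\PP^1$ with a marking and a tangent vector at $\infty$. The space of parametrized quasimaps used in \cite[\S1.10]{Zh}, with the marking fixed at $\infty$, is a torsor over it under the group of translations. The Lie algebra of this group has Euler class $z$. Hence $\mathbf r\,\iota_*I_{0,1,\ell}$ is the degree-$\ell$ part of $zI(q,z)$, in the normalization of \cite{CCK}. Gluing $\mu_{0,1,\ell}$ by $\Delta^!$ is thus the insertion of the degree-$\ell$ part of $[zI-z]_+$.

The $\cZ_\epsilon$-admissible graphs are stars, with one white vertex and $k\ge0$ black tails. The contraction
\[
c:\Mb\longrightarrow Q^\epsilon_{g,n}(\PP^N,d)\times Y^n
\]
forgets the moduli of the tails, so $c_*$ factors through $A_*^{\cZ_\epsilon}$. It takes a filling of a quasimap to the induced quasimap to $\PP^N$. Applying $c_*$ to \eqref{eq:main} expresses the $\epsilon$-stable class as the sum over $k$ of $1/k!$ times the Gromov--Witten class with $k$ insertions of $\sum_{\ell<1/\epsilon}\mu_{0,1,\ell}(-\psi)$.

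Now let $\epsilon_-<1/d_0<\epsilon_+$ lie in adjacent chambers. In the formula for $\epsilon_-$, separate the insertions of degree $d_0$. Sum the others using the formula for $\epsilon_+$ with extra markings. The result is \cite[Theorem 1.11.1]{Zh}. That paper records the degrees of all line bundles on $[W/G]$. This makes no difference, because only finitely many classes occur in its formula, and by Lemma~\ref{lem:pres} we may assume that characters separate them.

\section{Rational bridges}

\subsection{The $I$-function of a node}
Let $X\subset\PP^N$ be a smooth complete intersection of degrees $l_1,\dots,l_c$, with $G=\CC^*$ and $V=\CC^{N+1}$. Let $H_1,H_2$ be the hyperplane classes on $X\times X$. For real $\lambda$ put
\[
\Phi_\lambda(H,z)=\frac{\prod_{a}\prod_{0<k<l_a\lambda}(l_aH+kz)}{\prod_{0<k<\lambda}(H+kz)^{N+1}},\qquad
\omega(\lambda)=H_1+\lambda z_1-H_2-(d-\lambda)z_2 ,
\]
where $k$ runs over integers.

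\begin{proposition}\label{prop:bridge}
For $d>0$ and any choice of $E$ and $j_0$,
\[
I_{0,2,d}=-q^d\int_0^d\frac{\Phi_\lambda(H_1,z_1)\,\Phi_{d-\lambda}(H_2,z_2)}{\omega(\lambda)^2}\,d\lambda .
\]
The numerator is a step function, and $\int_\lambda^{\lambda'}\omega^{-2}$ means $(\lambda'-\lambda)/\big(\omega(\lambda)\omega(\lambda')\big)$.
\end{proposition}
\begin{proof}
Trivialize the cotangent lines and $\cL$ at the two markings. The curve then has coordinates $y_1,y_2$ vanishing at the markings, with $y_1^{-1}y_2^{-1}=t$. For $t\ne0$, the bundle $\cL$ has normalized frames $e_1,e_2$ on the two charts, with $e_1=vy_2^de_2$. So the framed bundles on smooth curves form a torus with coordinates $(t,v)$. Their equivariant weights are $z_1+z_2$ and $-\omega(0)$.

Let $M$ be divisible by all nonzero weights of $E$. Subdivide the half plane $\operatorname{val}t>0$ along the rays where $\operatorname{val}v/\operatorname{val}t\in\frac1M\mathbb Z$. Let $S$ be the resulting toric surface, which is locally of finite type. Consider the chart given by consecutive slopes $\lambda<\lambda'$, and pick $\lambda^*$ strictly between them. For a weight $j$ of $E$, extend $\cL^j$ over this chart by using the frames near the markings, and away from the markings the free $\cO_S$-module with basis
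\[
y_1^ke_1^j\quad(k\le j\lambda^*),\qquad y_2^ke_2^j\quad(k<j(d-\lambda^*)).
\]
The relation $y_1^ke_1^j=t^{-k}v^jy_2^{jd-k}e_2^j$ shows that this module is stable under $y_1^{-1}$ and $y_2^{-1}$, and that the constructions on different charts agree. For $j\neq0$, its fiber at the torus-fixed point is the direct image of a line bundle on the normalization. So it is flat with torsion-free fibers. The operations extend across the nodes, which have codimension two.

We obtain a map from $S$ to the stack of framed singular bundles on these curves, and it is an isomorphism over $t\neq0$. It is quasi-compact, because the degrees of $\cL$ on the components bound the slope. By (H), a framed smoothing is determined by its generic fiber, so it lifts to $S$. Hence the map is proper and birational. We may therefore compute $I_{0,2,d}$ after base change to $S$, using the localization formula \cite{GP}.

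The section $s$ does not vanish at the markings. At a $T$-fixed point, $T$ therefore acts trivially on the fibers of $\cL$ there, and every coordinate of nonzero $T$-weight vanishes. So the fixed locus has one copy of $X\times X$ for each interval $[\lambda,\lambda']\subset[0,d]$. On it the section is a multiple of $e_i$ on the $i$-th component.

The rational characters $vt^{-\lambda}$ and $v^{-1}t^{\lambda'}$ span the dual cone and have weights $-\omega(\lambda)$ and $\omega(\lambda')$. So the equivariant multiplicity of $S$ at the fixed point is $-(\lambda'-\lambda)/\big(\omega(\lambda)\omega(\lambda')\big)$. The sheaves $\mathcal V$ and $\mathcal U$ have no $H^1$ there. Their moving sections are the basis elements above with $k>0$, of weights $jH_i+kz_i$. These contribute $\Phi_{\lambda^*}(H_1,z_1)\Phi_{d-\lambda^*}(H_2,z_2)$.
\end{proof}

Together with Theorem~\ref{thm:mirror}, this determines the two-point descendants of genus zero. Formulas for those were obtained by a different method in \cite{Zi}.

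\begin{example}
For a plane cubic, Proposition~\ref{prop:bridge} gives
\[
I_{0,2,1}=q\Big(-1+\frac{5H_1H_2}{z_1z_2}\Big).
\]
Thus $\mu_{0,2,1}=-q$. The remaining term agrees with \eqref{eq:mirror}. Indeed, $\mu_{0,1,1}=q(6z+15H)$, and a white vertex of degree zero with two legs and one tail contributes the diagonal pushforward of $15qH/(z_1z_2)$.
\end{example}

\subsection{Proof of Corollary~\ref{cor:quintic}}
Write the $I$-function of the quintic as
\[
\mathbb I(z)=\sum_{d\geq0}q^d\,\mathbb I_d=a_0+a_1H/z+\cdots,\qquad
\mathbb I_d=\frac{\prod_{k=1}^{5d}(5H+kz)}{\prod_{k=1}^d(H+kz)^5}.
\]
Put $D=H+zq\partial_q$, and let $D_i$ be this operator acting on the $i$-th factor of $\mathbb I(z_1)\otimes\mathbb I(z_2)$. Put $\eta=\frac15\sum_{i+j=3}H_1^iH_2^j$.

\emph{The generating series.} Let $\Psi$ be the numerator in Proposition~\ref{prop:bridge}, extended by zero outside $[0,d]$. Summation by parts gives
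\[
(z_1+z_2)I_{0,2,d}=q^d\sum_{\lambda\in\frac15\mathbb Z}\frac{\Psi(\lambda-0)-\Psi(\lambda+0)}{\omega(\lambda)}.
\]
For $\lambda\in[0,d]$ not an integer, the summand is $-5\Phi_\lambda\Phi_{d-\lambda}$. For an integer $\lambda$ it is
\[
\tfrac15\sum_{i+j=3}(H_1+\lambda z_1)^i(H_2+(d-\lambda)z_2)^j\;\mathbb I_\lambda\otimes\mathbb I_{d-\lambda},
\]
where at the endpoints we use $H^4=0$. Therefore
\[
\eta+(z_1+z_2)\sum_{d>0}I_{0,2,d}=\mathsf B\,(\mathbb I\otimes\mathbb I),
\]
with
\[
\mathsf B=\frac15\sum_{i+j=3}D_1^iD_2^j-5q\sum_{i+j=3}\prod_{k=1}^i(5D_1+kz_1)\prod_{k=1}^j(5D_2+kz_2).
\]
Put $\mathsf Y=(1-5^5q)^{-1}$ and $\mathsf X=1-\mathsf Y$. Define operators $\mathsf e_i=D^i$ for $i\le2$ and $\mathsf e_3=D^3+\mathsf XzD^2+\frac25\mathsf Xz^2D$. Expanding the products gives
\begin{equation}\label{eq:B}
5\mathsf Y\mathsf B=\sum_{i+j=3}\mathsf e_i\otimes\mathsf e_j+\mathsf X(z_1+z_2)\,\Xi,
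\end{equation}
where
\[
\Xi=\frac{D_1^2+3D_1D_2+D_2^2}5+\frac{(z_1+2z_2)D_1+(2z_1+z_2)D_2}{25}+\frac{6z_1^2-4z_1z_2+6z_2^2}{125}.
\]

\emph{The Feynman sum.} The $\cZ_{\rm DM}$-admissible graphs come from the dual graphs of stable curves of genus $g$. One assigns degrees to the vertices, subdivides each edge by a black vertex of positive degree, and attaches black tails. By Theorem~\ref{thm:main}, $\mathsf F_g$ is a sum over these dual graphs, with $\sum_{d>0}\mu_{0,2,d}(-\psi,-\psi')$ on each edge. The tails insert $(1-a_0)\psi+a_1H$. By the dilaton equation, a vertex then carries $a_0^{2-2g_v-n_v}$ times the descendant correlator at the point $(a_1/a_0)H$.

Let $\mathsf S(z)=1+O(z^{-1})$ be the fundamental solution of the quantum differential equation at that point, so that $\mathbb I=a_0\mathsf S(z)1$ by \cite{Gi}. The classes $\mathsf f_i(z)=\mathsf S(z)^{-1}\mathsf e_i\mathbb I$ are polynomials in $z$. By \cite{KM}, a descendant insertion $\gamma(-\psi)$ equals the ancestor insertion $[\mathsf S(z)^{-1}\gamma(z)]_+$ at $z=-\bar\psi$. The series
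\[
\frac{\eta-(\mathsf S(z_1)^{-1}\otimes\mathsf S(z_2)^{-1})\eta}{z_1+z_2}
\]
has only negative powers of $z_1$ and $z_2$, by the unitarity of $\mathsf S$. Hence, by \eqref{eq:B}, the edge term in ancestors is
\[
\mathsf V+\frac{\mathsf X}{5\mathsf Y}\,\tilde\Xi,\qquad
\mathsf V=\frac{(5\mathsf Y)^{-1}\sum_{i+j=3}\mathsf f_i(z_1)\otimes\mathsf f_j(z_2)-\eta}{z_1+z_2}.
\]
Here $\tilde\Xi$ is obtained from $\Xi$ by replacing $D_1^iD_2^j$ with $\mathsf f_i(z_1)\otimes\mathsf f_j(z_2)$.

\emph{Polynomiality.} We now use the A-model Feynman rule of \cite[Theorem 2]{CGL}, with all gauge parameters zero. The columns of its matrix $R^{\mathbf A}(\psi)^{-1}$ are the classes $\mathsf f_i(-\psi)$, and it says the following. Form the sum over the dual graphs of stable curves of genus $h$ with $m$ markings, with the above vertices, with $\mathsf V$ on the edges, and with insertions $z^a\mathsf f_i(z)$ on the legs. Then $(5\mathsf Y)^{h-1}$ times this sum is a polynomial in $\mathsf X$ of degree at most $3h-3+m$.

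In the expression for $\mathsf F_g$, first sum over the edges carrying $\mathsf V$. Then $(5\mathsf Y)^{g-1}\mathsf F_g$ becomes a graph sum with these polynomials at the vertices and with a constant multiple of $\mathsf X$ on each edge. A graph with $e$ edges contributes a polynomial in $\mathsf X$ of degree at most
\[
\sum_v(3g_v-3+n_v)+e=3g-3 .
\]
Multiplying by $(1-5^5q)^{3g-3}$ proves the corollary. \qed

\end{document}
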